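\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CY}{\mathcal{Y}}
\renewcommand{\Re}{\mathrm{Re}\,}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Prime Geodesic Theorem for $\PGL_2(\BC)$]{On the Prime Geodesic Theorem for Arbitrary Cofinite Subgroups of $\PGL_2(\BC)$}
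\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the error term $O(X^{5/3+\varepsilon})$ in Sarnak's prime geodesic theorem can be replaced by $O(X^{5/3-\delta})$, with $\delta>0$ absolute, for every cofinite discrete subgroup of $\PGL_2(\BC)$. For cocompact groups any $\delta<1/1005$ is admissible. No arithmetic hypothesis is made. The saving comes from factoring closed geodesics in the Bruhat coordinates.
\end{abstract}

\maketitle

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}

Selberg's trace formula counts the closed geodesics of norm at most $X$ on a hyperbolic surface of finite area with an error $O(X^{3/4})$. In \cite{Iw}, Iwaniec lowered this exponent for $\PSL_2(\BZ)$ by means of the Kuznetsov trace formula and Weil's bound for Kloosterman sums. See \cite{AR} for the later history and the most recent progress.

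For a cofinite group $\Gamma\subset\PGL_2(\BC)$, the main term has size $X^2$ (see \cite{DeG,GW}), and Sarnak \cite{Sa} obtained the error term $O(X^{5/3+\varepsilon})$ in 1983. The exponent arises as follows. Truncating the spectrum at height $T$ costs $X^2/T$, and the remaining eigenvalues contribute at most $XT^2$ by Weyl's law. These balance at $T=X^{1/3}$. An improvement therefore requires cancellation among the numbers $X^{it_j}$ with $t_j\approx X^{1/3}$.

Such cancellation has been found for Bianchi groups. For $\PSL_2(\BZ[i])$, Koyama \cite{Ko} gave a conditional improvement, and Balkanova, Chatzakos, Cherubini, Frolenkov and Laaksonen \cite{BCCFL} proved the exponent $13/8$. Further progress was made in \cite{BF,BBCL} and, for Bianchi manifolds, by Li and Qi \cite{LQ}. All these works depend on arithmetic, through Kloosterman sums and $L$-functions. Qi \cite{Qi} established the Kuznetsov formula for every cofinite group with cusps, but no substitute for Weil's bound is known in that generality. For general $\Gamma$, the exponent $8/5$ holds in mean square \cite{BCCFL}. To our knowledge, the pointwise exponent $5/3$ has not been improved for any non-arithmetic group.

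\vskip 5pt

The purpose of this paper is to improve it for all cofinite groups, and in particular for all closed hyperbolic three-manifolds (Theorem \ref{thm: main}).

We estimate the sum of $N(P)^{i\tau}$ over closed geodesics directly, on average over $\tau\asymp T$. From \cite{CPS,Qi} we take the idea of using test functions that are supported on the open Bruhat cell and are not of a fixed $K$-type. Each closed geodesic is cut into eight arcs. Cauchy's inequality leads to pairs of geodesics with a long common arc, and the average over $\tau$ forces the two to have nearly equal lengths. This condition splits the resulting bilinear form into small blocks. A fourth moment over the Bruhat coordinates of the middle arc then shows that most blocks have small norm.

Several ingredients have well-known antecedents. Extracting cancellation from the nonlinearity of the length function goes back to Dolgopyat \cite{Do}. Additive energy and multilinear decompositions of words were used for hyperbolic manifolds of infinite volume by Dyatlov and Zahl \cite{DZ} and by Bourgain and Dyatlov \cite{BD}. Lemma \ref{lem: L4} is a complex version of the $L^4$ argument of Carleson and Sj\"olin \cite{CS}, in the form given by H\"ormander \cite{Ho}. The inequality \eqref{eq: double sieve} is a variant of the double large sieve of Bombieri and Iwaniec \cite{BI}.

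\section{Notations and Statement of Theorem}

\subsection{ }

Let $\Gamma\subset\PGL_2(\BC)=\PSL_2(\BC)$ be discrete and cofinite. It may be cocompact and it may have torsion. A loxodromic (possibly hyperbolic) element $P$ has, up to sign, eigenvalues $\lambda^{\pm1}$ with $|\lambda|>1$, and its norm is $N(P)=|\lambda|^2$. For $P\in\Gamma$, the centralizer of $P$ in $\Gamma$ is the product of an infinite cyclic group $\langle P_0\rangle$ and a finite group of order $e(P)$. Put
\[
\Lambda(P)=\frac{\log N(P_0)}{e(P)},\qquad \Psi_\Gamma(X)=\sum_{N(P)\le X}\Lambda(P),
\]
where $P$ runs over the loxodromic conjugacy classes of $\Gamma$. Write the discrete eigenvalues of the Laplacian on $\Gamma\backslash\BH^3$ as $s_j(2-s_j)=1+t_j^2$, and let
\[
\CM_\Gamma(X)=\sum_{1<s_j\le2}\frac{X^{s_j}}{s_j}=\frac{X^2}{2}+\cdots .
\]

\subsection{ }

In computations we use $G=\SL_2(\BC)$ and denote the preimage of $\Gamma$ by the same letter. Let $|g|$ be the largest modulus of an entry of $g$. The Bruhat coordinates of $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, with $c\ne0$, are
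\[
\xi_g=a/c,\qquad \eta_g=-d/c,\qquad c_g=c .
\]
The Haar measure is $dg=|c|^2d\xi\,d\eta\,dc$, with Lebesgue measure on $\BC$. Matrix multiplication gives
\begin{gather}
c_{gh}=c_gc_h(\xi_h-\eta_g),\quad
\xi_{gh}=\xi_g-\frac{1}{c_g^2(\xi_h-\eta_g)},\quad
\eta_{gh}=\eta_h+\frac{1}{c_h^2(\xi_h-\eta_g)},\label{eq: product}\\
\mathrm{tr}(gh)=c_gc_h\big((\xi_h-\eta_g)(\xi_g-\eta_h)-c_g^{-2}-c_h^{-2}\big).\label{eq: trace}
\end{gather}
In terms of M\"obius maps, $\xi_{gh}=g(\xi_h)$ and $\eta_{gh}=h^{-1}(\eta_g)$.

\subsection{ }

Let $D_0$ and $D_1$ be the closed discs of radius $1/10$ about $0$ and $1$. For $M\ge1$ let
\[
\CB(M)=\big\{g:\ \xi_g\in D_1,\ \eta_g\in D_0,\ |c_g|^2\asymp M\big\},
\]
with absolute constants in $\asymp$. This set has volume $\asymp M^2$. The \emph{normalized coordinates} of $g\in\CB(M)$ are $\xi_g$, $\eta_g$ and $t_g=c_g/\sqrt M$.

Implied constants may depend on $\Gamma$ and $\varepsilon$, but an exponent written $O(1)$ is absolute. The value of $\varepsilon$ may change from line to line.

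\subsection{Main Theorem}

\begin{thm}\label{thm: main}
There is an absolute constant $\delta>0$ such that, for every cofinite discrete subgroup $\Gamma\subset\PGL_2(\BC)$,
\[
\Psi_\Gamma(X)=\CM_\Gamma(X)+O_\Gamma\big(X^{5/3-\delta}\big).
\]
If $\Gamma$ is cocompact, then the error term is $O_{\Gamma,\varepsilon}\big(X^{5/3-1/1005+\varepsilon}\big)$.
\end{thm}

\begin{rem}
For torsion-free $\Gamma$, partial summation shows that the number of oriented primitive closed geodesics of length at most $\log X$ is
\[
\sum_{1<s_j\le2}\mathrm{li}(X^{s_j})+O_\Gamma(X^{5/3-\delta}).
\]
The constant $\delta$ is effective and does not depend on the spectral gap. We have not tried to optimize it. For $\PSL_2(\BZ[i])$, the arithmetic results quoted above are stronger.
\end{rem}

\section{Spectral Analysis of the Length Spectrum}

Fix a nonnegative $W\in C_c^\infty(\BR_+)$ with $W=1$ on $[1/2,1]$. For large $X$ and real $\tau$ define
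\[
S(\tau)=\sum_P\Lambda(P)W\Big(\frac{N(P)}X\Big)N(P)^{i\tau},\qquad
S_0(\tau)=\int W\Big(\frac yX\Big)y^{i\tau}d\CM_\Gamma(y).
\]
Note that $S_0(\tau)\ll X^2(1+|\tau|)^{-10}$.

\subsection{The Selberg Trace Formula}

Let $g$ be even, smooth and supported on $|x|=\log X+O(1)$, and let $h(t)=\int g(x)e^{itx}dx$. The trace formula (\cite[\S6.5]{EGM}, \cite{Fr}) implies
\begin{align*}
\sum_P\frac{\Lambda(P)g(\log N(P))}{|\lambda-\lambda^{-1}|^2}
={}&\sum_jh(t_j)-\frac1{4\pi}\int h(t)\frac{\varphi'}{\varphi}(1+it)dt\\
&+O\Big(|h(0)|+\int|h(t)|(1+t^2)dt\Big).
\end{align*}
Here $\varphi$ is the scattering determinant, which is absent if $\Gamma$ is cocompact. The error term absorbs the identity, elliptic and cusp contributions. We also need the standard bounds (see \cite{EGM,GW})
\[
\#\{j:|t_j|\le T\}+\int_{-T}^T\Big|\frac{\varphi'}{\varphi}(1+it)\Big|dt\ll T^3,\qquad \Psi_\Gamma(X)\ll X^2 .
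\]

Take $g(x)=e^{(1+i\tau)|x|}W(e^{|x|}/X)$. The left side of the trace formula is then $S(\tau)+O(X)$, and the eigenvalues with $s_j>1$ contribute $S_0(\tau)+O(X)$. For real $t$ we have $h(t)\ll X\sum_\pm(1+|\tau\pm t|)^{-10}$. Hence
\begin{equation}\label{eq: trivial}
\frac1T\int_{-T}^T|S(\tau)-S_0(\tau)|d\tau\ll XT^2,\qquad T\ge1 .
\end{equation}

\subsection{Reduction to a Mean Value}

\begin{lem}\label{lem: smoothing}
For $1\le U\le X$, the quantities $\Psi_\Gamma(X)-\Psi_\Gamma(X/2)$ and $\CM_\Gamma(X)-\CM_\Gamma(X/2)$ differ by
\[
\ll\frac{X^2}U+\int_{-U}^U\frac{|S(\tau)-S_0(\tau)|}{1+|\tau|}d\tau .
\]
\end{lem}

\begin{proof}
Let $I=(-\log2,0]$. The Beurling--Selberg functions \cite{Va} satisfy $f_-\le1_I\le f_+$ and $\|f_\pm-1_I\|_1\ll1/U$, and their Fourier transforms are supported on $[-U,U]$. These transforms are thus $O(1/(1+|\tau|))$. Integrate $W(y/X)f_\pm(\log(y/X))$ against $d\Psi_\Gamma(y)$ and $d\CM_\Gamma(y)$, and apply Fourier inversion.
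\end{proof}

Our main task is to improve \eqref{eq: trivial} when $T$ is close to $X^{1/3}$.

\begin{prop}\label{prop: main}
There are absolute constants $A_0,C\ge1$ with the following property. Suppose that
\begin{equation}\label{eq: parameters}
X=\frac{T^3n}{Ak},\qquad A_0\le A\le T^{1/100},\qquad k,n\ge T^{1/10},\qquad kn\le T^{1/4}.
\end{equation}
Then for $1\le K\le k$ we have
\[
\frac1T\int_T^{2T}|S(\tau)|d\tau\ll XT^{2+\varepsilon}\Big(K^C\big(A^{-1}+A^{3/4}n^{1/2}k^{-5/8}\big)+K^{-1/2}\Big).
\]
If $\Gamma$ is cocompact, one may take $K=1$ and omit the last term.
\end{prop}

The proof occupies \S\S\ref{sec: lattice}--\ref{sec: mean square}. There we assume \eqref{eq: parameters} and $\tau\asymp T$, and we write
\[
\chi(z)=|z|^{2i\tau},\qquad H=kn .
\]
A quantity is \emph{negligible} if it is $O(T^{-1000})$.

\section{Lattice Points and Oscillatory Integrals}\label{sec: lattice}

\subsection{The Cusps}

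For $g\in\Gamma\backslash G$ let $\kappa(g)=\#\{\gamma\in g^{-1}\Gamma g:|\gamma|\le2\}$. The ball $|h|\le Z$ is covered by $O(Z^4)$ translates of any fixed neighbourhood of $1$, so
\begin{equation}\label{eq: ball}
\#\{\gamma\in g^{-1}\Gamma g:|\gamma|\le Z\}\ll\kappa(g)Z^4,\qquad Z\ge1 .
\end{equation}
In particular $\kappa(gh)\ll|h|^8\kappa(g)$.

The function $\kappa$ is bounded on compact sets. Suppose that $g$ lies at large height $y$ in a cusp (see \cite[Chapter 2]{EGM}). Then the bounded elements of $g^{-1}\Gamma g$ belong to the stabilizer of the cusp. This group contains, with finite index, a plane lattice of translations scaled by $1/y$. Thus $\kappa(g)\asymp y^2$. The volume element is $dy/y^3$, so
\begin{gather}
\vol\{g:\kappa(g)>K\}\ll1/K,\label{eq: cusp volume}\\
\#\{\gamma\in g^{-1}\Gamma g:0<|\gamma-1|\le\sigma\}\ll\sigma^2\kappa(g),\qquad0<\sigma\le1 .\label{eq: near identity}
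\end{gather}
Moreover, a loxodromic element fixes no cusp. So if $g^{-1}\Gamma g$ contains a loxodromic $\gamma$ with $|\gamma|\le X$, then $\kappa(g)\le X^{O(1)}$.

We let $\CY$ stand for any set of the form $\{g\in\Gamma\backslash G:\kappa(g)\le X^{O(1)}\}$. By \eqref{eq: cusp volume},
\begin{equation}\label{eq: log}
\int_\CY\kappa(gh)\,dg\ll\log X,\qquad |h|\le X .
\end{equation}

\subsection{Spacing}

Put $\Gamma_{g,g'}(M)=g^{-1}\Gamma g'\cap\CB(M)$.

\begin{lem}\label{lem: spacing}
A disc of radius $\sigma\ge1/M$ contains $\xi_\gamma$ for $O(\kappa(g')\sigma^2M^2)$ elements $\gamma\in\Gamma_{g,g'}(M)$, and it contains $\eta_\gamma$ for $O(\kappa(g)\sigma^2M^2)$ of them.
\end{lem}

\begin{proof}
If $|\xi_\gamma-\xi_{\gamma'}|\le1/M$, then $\gamma^{-1}\gamma'\in g'^{-1}\Gamma g'$ has bounded entries. If $|\eta_\gamma-\eta_{\gamma'}|\le1/M$, then so does $\gamma'\gamma^{-1}\in g^{-1}\Gamma g$. Now use \eqref{eq: ball}.
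\end{proof}

\begin{lem}\label{lem: pairs}
Count pairs $w,w'\in\Gamma_{g,g'}(M)$ of one of the following two kinds, and integrate the count over $g\in\CY$ and $g'\in\Gamma\backslash G$.

{\rm(1)} Let $H^3\le M$. For pairs whose three normalized coordinates differ by $O(1/H)$, the integral is $O(M^4H^{-6}\log X)$.

{\rm(2)} Let $M\le T^2$. For pairs with $w'\ne\pm w$ whose coordinates $\xi$ and $\eta$ differ by $O(1/T)$, the integral is $O(M^3T^{-2}\log X)$.
\end{lem}

\begin{proof}
Write $w'=\gamma w$ with $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in g^{-1}\Gamma g$. Set $x=\xi_w$ and $J=cx+d$. Then
\[
\xi_{w'}=\gamma x,\qquad c_{w'}=Jc_w,\qquad\eta_{w'}=\eta_w+c/(Jc_w^2),
\]
and so $|J|\asymp1$. After unfolding, the integral over $g'$ is $O(M^2)$ times the sum over $\gamma$ of the area of the set of possible $x\in D_1$.

(1) The conditions give $\gamma x-x\ll1/H$, $J-1\ll1/H$ and $c\ll M/H$. The area of a set is $H^2/\pi$ times the integral over $x_0$ of the area of its part with $|x-x_0|\le1/H$. Let $h\in G$ act by $h(x')=x_0+x'/H$. Put $x=h(x')$ and $\gamma'=h^{-1}\gamma h$, with entries $a',b',c',d'$. Then
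\[
|x'|\le1,\qquad\gamma'x'\ll1,\qquad c'x'+d'=J,\qquad c'=c/H\ll M/H^2 .
\]
Since $a'=1/J+c'\gamma'x'$ and $b'=J\gamma'x'-a'x'$, we have $|\gamma'|\ll1+|c'|$. The possible $x'$ have area $O(\min(1,|Hc'|^{-2}))$. By \eqref{eq: ball} and dyadic summation over $|c'|$, the sum of the areas is
\[
\ll\big(1+M^2H^{-6}\big)\int_{|x_0|\le3}\kappa(gh)\,dx_0 .
\]
The claim now follows from \eqref{eq: log}.

(2) This time $\gamma x-x\ll1/T$ and $c\ll M/T$. For each $x$ conjugate by $h(x')=x+x'/T$. Then $d'=J$, $b'=JT(\gamma x-x)\ll1$ and $c'\ll\theta$, where $\theta=M/T^2$. Hence $\gamma'$ is bounded. By the invariance of $dg$, it suffices to show that
\[
\int_\CY\#\{\gamma\in g^{-1}\Gamma g:\ \gamma\ne\pm1,\ |\gamma|\ll1,\ c\ll\theta\}\,dg\ll\theta\log X .
\]
Replace $g$ by $g\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$, enlarge $\CY$, and average over $|z|\le1$. The entry $c$ becomes $c+(d-a)z-bz^2$. This polynomial has a coefficient $\gg\sigma_\gamma$, where $\sigma_\gamma=\min_\pm|\gamma\pm1|$. So it is $O(\theta)$ only on a set of area $O(\theta/\sigma_\gamma)$. By \eqref{eq: ball} and \eqref{eq: near identity}, the sum of $1/\sigma_\gamma$ over the bounded $\gamma\ne\pm1$ is $O(\kappa(g))$. Apply \eqref{eq: log} again.
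\end{proof}

\subsection{Three Standard Devices}\label{sec: devices}

\subsubsection*{Separation of variables}
A \emph{smooth weight} is a function that stays in a bounded subset of $C_c^\infty$ as the parameters vary. By Fourier inversion, it is an integral of products of unimodular functions of its individual variables, against a measure of bounded total mass.

\subsubsection*{Local constancy}
Let $\phi$ be smooth and supported on the unit ball of $\BR^D$. Assume that it has integral $1$ and that its other moments vanish up to a large order depending on $\varepsilon$. Put $\phi_\Delta(x)=\Delta^{-D}\phi(x/\Delta)$, and take $\phi$ even. Suppose that $\partial^\alpha F\ll_\alpha T^{O(1)}(T^\varepsilon\Delta)^{-|\alpha|}$. By Taylor's formula, $F-F*\phi_\Delta$ is negligible. In particular, up to a negligible error,
\begin{equation}\label{eq: locally constant}
|F(x)|^s\ll\Delta^{-D}\int_{|x'-x|\le\Delta}|F(x')|^sdx',\qquad s=2,4 .
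\end{equation}

\subsubsection*{Orthogonality}
Let $\omega\ge1_{D_0}$ be smooth and supported on $|z|\le1/5$, and let $\xi,\xi'\in D_1$. The gradient of $\log|(\xi-z)/(\xi'-z)|$ has size $\asymp|\xi-\xi'|$, and its higher derivatives are $O(|\xi-\xi'|)$. Integration by parts gives
\begin{equation}\label{eq: orthogonality}
\int\chi\Big(\frac{\xi-z}{\xi'-z}\Big)\omega(z)dz\ll(1+T|\xi-\xi'|)^{-10}.
\end{equation}
Here, and in the next lemma, $D_0$ and $D_1$ may be interchanged.

\subsection{A Fourth Moment}

We use the following theorem of H\"ormander \cite[Theorem 1.1]{Ho}. Let $a\in C_c^\infty(\BR^D\times\BR^D)$, and let $\Phi$ be smooth and real, with $\det\partial_x\partial_y\Phi\ne0$ on the support of $a$. Then the operator with kernel $ae^{i\lambda\Phi}$ has norm $O(\lambda^{-D/2})$ on $L^2$, uniformly for $\Phi$ in a compact family.

\begin{lem}\label{lem: L4}
Let $|f|\le1_{D_0}$, and put $L(\xi,\xi')=\int f(z)\chi\big((\xi-z)/(\xi'-z)\big)dz$. For $1/T\le h\le1$, the integral of $|L|^4$ over the $\xi,\xi'\in D_1$ with $h\le|\xi-\xi'|\le2h$ is $O(h^{-2}T^{-4}\log T)$.
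\end{lem}

\begin{proof}
We have
\[
L(\xi,\xi')^2=\iint f(z_1)f(z_2)\chi\big(\Pi(\xi)/\Pi(\xi')\big)dz_1dz_2,
\]
where $\Pi(\xi)=(\xi-z_1)(\xi-z_2)=\xi^2-e_1\xi+e_2$. The region $|z_1-z_2|\le1/(hT)$ contributes $O((hT)^{-2})$, which is acceptable.

In the remaining region use $(e_1,e_2)$ as variables. The substitution is two-to-one and has Jacobian $|z_1-z_2|^2$. The new amplitude therefore has squared $L^2$ norm $\ll\iint|z_1-z_2|^{-2}dz_1dz_2\ll\log T$.

Write $\xi'=\xi+h\zeta$, with $1\le|\zeta|\le2$. The phase is $2\tau h$ times the real part of $h^{-1}\log(\Pi(\xi)/\Pi(\xi+h\zeta))$, which is smooth up to $h=0$. The complex mixed Hessian of the latter function, with respect to $(\xi,\zeta)$ and $(e_1,e_2)$, has determinant
\[
\pm\,\zeta\,\frac{(\xi-z_1)(\xi'-z_2)+(\xi-z_2)(\xi'-z_1)}{\Pi(\xi)^2\,\Pi(\xi')^2}.
\]
Each of the four differences is within $1/5$ of $1$, so this is bounded away from zero. Up to a constant, the real determinant is its squared modulus. H\"ormander's theorem with $D=4$ gives $\iint|L|^4d\xi d\zeta\ll(hT)^{-4}\log T$. Finally $d\xi'=h^2d\zeta$.
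\end{proof}

\section{Factorization of Closed Geodesics}

\subsection{The Eight Factors}

A \emph{factor of size $M$} is an element of $\CB(M)$ with $|\xi-1|\le1/50$ and $|\eta|\le1/50$. We shall use eight factors $\gamma_1,\dots,\gamma_8$, with the following names and sizes.
\[
\begin{array}{c|cccccccc}
\gamma_i&o&q&u&l&m&r&v&p\\ \hline
M_i&A&T/(Ak)&k&n&T/H&n&k&T/(Ak)
\end{array}
\]
The product of the sizes is $X$. Take $A_0$ large. By \eqref{eq: product}, a product of factors lies in $\CB(M)$, where $M$ is the product of their sizes, and its $\xi$ and $\eta$ are within $1/20$ of $1$ and $0$.

\begin{lem}\label{lem: factorization}
There is a smooth weight $\mathcal W$ in the normalized coordinates of the eight factors, independent of $\tau$, such that
\[
S(\tau)=\int_{\CY^8}S_{\mathbf g}(\tau)\,d\mathbf g,\qquad
S_{\mathbf g}(\tau)=\sum_{\gamma_i\in g_{i-1}^{-1}\Gamma g_i}\mathcal W(\gamma_1,\dots,\gamma_8)N(\gamma_1\cdots\gamma_8)^{i\tau}.
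\]
Here $\mathbf g=(g_1,\dots,g_8)$ and $g_0=g_8$.
\end{lem}

\begin{proof}
Let $\gamma^+$ and $\gamma^-$ be the attracting and repelling fixed points of a loxodromic $\gamma\in G$. Put $F(\gamma)=F_0(\gamma^+,\gamma^-)W(N(\gamma)/X)$, where $F_0\ge0$ is a smooth bump supported within $1/100$ of $(1,0)$. Set $F=0$ on the other elements of $G$.

The centralizer $G_P$ of a loxodromic $P\in\Gamma$ is a torus, in which $\Gamma\cap G_P$ has covolume proportional to $\Lambda(P)$. The quotient $G_P\backslash G$ is the space of ordered pairs of distinct boundary points. So, once $F_0$ is normalized, unfolding gives
\begin{equation}\label{eq: unfolded}
S(\tau)=\int_{\Gamma\backslash G}\sum_{\gamma\in g^{-1}\Gamma g}F(\gamma)N(\gamma)^{i\tau}dg .
\end{equation}
We have $c_\gamma=(\lambda-\lambda^{-1})/(\gamma^+-\gamma^-)$, $\xi_\gamma=\gamma^++1/(\lambda c_\gamma)$ and $\eta_\gamma=\gamma^--1/(\lambda c_\gamma)$. Thus $F$ is a smooth weight on $\CB(X)$.

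Fix $\gamma$ and consider its factorizations $\gamma=hh'$. By \eqref{eq: product} they are parametrized by $(\eta_h,c_h,\xi_{h'})$, and
\begin{equation}\label{eq: Jacobian}
dh=|c_h|^{-2}|\xi_{h'}-\eta_h|^{-4}d\eta_h\,dc_h\,d\xi_{h'} .
\end{equation}
Hence there is a fixed smooth $V$, supported within $1/100$ of $(0,1,1)$, such that $\int_GV(\eta_h,c_h/\sqrt M,\xi_{h'})dh=1$ for all $\gamma$ and $M$.

Insert this identity into \eqref{eq: unfolded} seven times, splitting off $\gamma_1,\dots,\gamma_7$ in turn. Then fold the seven integrals over $G$ into integrals over $\Gamma\backslash G$. By \eqref{eq: product}, the product of $F$ and the seven functions $V$ is a smooth weight. Finally, a cyclic permutation of $\gamma_1\cdots\gamma_8$ is a loxodromic element of $g_i^{-1}\Gamma g_i$ with entries $O(\sqrt X)$. So only $g_i\in\CY$ contribute.
\end{proof}

\subsection{The Contribution of the Cusps}

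\begin{lem}\label{lem: cusps}
For $1\le K\le k$, the $\mathbf g$ with $\max_i\kappa(g_i)>K$ contribute $O(XT^{2+\varepsilon}K^{-1/2})$ to $S(\tau)$.
\end{lem}

\begin{proof}
This region is a disjoint union of eight product sets $\prod_i\CY_i$. In each of them some $\CY_i$ has volume $O(1/K)$, by \eqref{eq: cusp volume}. We treat one such set.

Let $w_1=oqul$ and $w_2=mrvp$. Their sizes are $M'_1=Tn$ and $M'_2=T^2/(Ak)$, and both lie in $[T,T^2/k]$. By \eqref{eq: trace}, $N(w_1w_2)^{i\tau}$ is
\[
\chi(c_{w_1}c_{w_2})\,\chi(\xi_{w_2}-\eta_{w_1})\,\chi(\xi_{w_1}-\eta_{w_2})
\]
times a function of the normalized coordinates with bounded derivatives. We absorb this function into $\mathcal W$, separate the eight variables, and unfold the integrals other than those over $g_0$ and $g_4$. We are left with the integral over $g_0,g_4$ of
\[
B=\sum_{w_1\in\Gamma_{g_0,g_4}(M'_1)}\ \sum_{w_2\in\Gamma_{g_4,g_0}(M'_2)}b_1(w_1)b_2(w_2)\chi(\xi_{w_2}-\eta_{w_1})\chi(\xi_{w_1}-\eta_{w_2}).
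\]
The coefficient $b_j(w)$ is an integral over the factorizations of $w$, so it is $O(1)$ by \eqref{eq: Jacobian}. Let $\nu_j$ be the smallest volume of $\CY_i$ among the five points $g_i$ that belong to $w_j$. Unfolding the other four gives
\[
\iint\sum_w|b_j(w)|\,dg_0dg_4\ll\nu_jM_j'^{\,2}.
\]

Divide the $(\xi,\eta)$-space into cubes of side $1/T$. Let $\|b\|^2$ be the sum, over these cubes, of the square of the mass of $|b|$ in the cube. By \eqref{eq: orthogonality}, the sum over $w_2$ has $L^2$ norm $O(\|b_2\|)$ as a function of $(\xi_{w_1},\eta_{w_1})\in D_1\times D_0$. Cauchy's inequality and \eqref{eq: locally constant} then give
\begin{equation}\label{eq: double sieve}
B\ll T^{2+\varepsilon}\|b_1\|\,\|b_2\| .
\end{equation}
On separating the pairs $w'=\pm w$ and using Lemma \ref{lem: pairs} (2) for the others, we find
\[
\iint\|b_j\|^2dg_0dg_4\ll M_j'^{\,2}(\nu_j+k^{-1}\log X).
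\]
Since $M'_1M'_2=X$ and $\min\nu_j\ll1/K$, one more application of Cauchy's inequality finishes the proof.
\end{proof}

\section{The Mean Square Away from the Cusps}\label{sec: mean square}

In this section $\mathbf g$ is fixed and $\kappa(g_i)\le K$ for all $i$. The letters $o,q,\dots,p$ run over the factors of the prescribed sizes in the cosets $g_{i-1}^{-1}\Gamma g_i$. We write $a\lessapprox b$ for $a\ll T^\varepsilon K^{O(1)}b$.

We shall often apply Lemma \ref{lem: spacing} to a product. For example, if $\xi_{ulm}$ is given to within $O(1/T)$, then $\xi_u$ is known to within $O(1/k)$. This leaves $O(K)$ choices for $u$. After that $\xi_{lm}=u^{-1}(\xi_{ulm})$ is known to within $O(k/T)$, and we continue with $l$ and $m$. So there are $\lessapprox1$ such triples $(u,l,m)$. In the same way, $\eta$ determines the factors from the right.

Let $M=T/H$ be the size of $m$. Divide $\BC^3$ into cubes $Q$ of side $1/H$, with centres $(\xi_Q,\eta_Q,t_Q)$. Let $\mu(Q)$ be the number of $m$ whose normalized coordinates lie in $Q$, and put
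\[
\CE=H^6M^{-4}\sum_Q\mu(Q)^2 .
\]
As $H^4\le T$, Lemma \ref{lem: pairs} (1) gives
\begin{equation}\label{eq: energy}
\int_{\CY^8}\CE\,d\mathbf g\ll\log X .
\end{equation}
Let $\mathbb E_\tau$ denote the average against a smooth weight in $\tau/T$ that majorizes $1_{[1,2]}$ and is supported on $[1/2,3]$. We shall prove that
\begin{equation}\label{eq: goal}
\mathbb E_\tau|S_{\mathbf g}(\tau)|^2\lessapprox X^2T^4\big(A^{-2}+\CE^{1/2}A^{3/2}nk^{-5/4}\big).
\end{equation}
Proposition \ref{prop: main} follows from \eqref{eq: energy}, \eqref{eq: goal} and Lemmas \ref{lem: factorization} and \ref{lem: cusps}. In the cocompact case $\kappa$ is bounded, and Lemma \ref{lem: cusps} is not needed.

\subsection{Cauchy's Inequality}

The products $ulm$ and $mrv$ have size $T$, and $poq$ has size at least $T$. Apply \eqref{eq: trace} to $ulmrv$ and $poq$, and then use \eqref{eq: product}. We see that $N(\gamma_1\cdots\gamma_8)^{i\tau}$ equals
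\[
\chi\big(c_{poq}\,c_{ulmrv}\,(\xi_{ulm}-\eta_{poq})(\xi_{poq}-\eta_{mrv})\big)
\]
times a function, with bounded derivatives, of $\tau/T$ and the normalized coordinates. We separate all these variables, including $\tau/T$. There are $\lessapprox T^4/A^2$ tuples $(p,o,q,u,v)$. By Cauchy's inequality, it is enough to bound
\begin{equation}\label{eq: Cauchy}
\frac{T^4}{A^2}\,\mathbb E_\tau\sum_{p,o,q,u,v}|U_{u,v}(\eta_{poq},\xi_{poq})|^2
\end{equation}
by the right side of \eqref{eq: goal}. Here
\[
U_{u,v}(z,y)=\sum_{l,m,r}\alpha_1(l)\alpha_2(m)\alpha_3(r)\,\chi\big(c_{ulmrv}(\xi_{ulm}-z)(y-\eta_{mrv})\big),
\]
and the coefficients $\alpha_i$ are unimodular and \emph{independent of $\tau$}.

We have $\xi_{ulm}=\xi_u+O(1/k)$ and $\eta_{mrv}=\eta_v+O(1/k)$. So \eqref{eq: locally constant} applies, with $\Delta=kT^{-1-\varepsilon}$, to $U_{u,v}(z,y)/\chi((\xi_u-z)(y-\eta_v))$. Also $\eta_{poq}=\eta_{oq}+O(k/T)$ and $\xi_{poq}=\xi_{po}+O(k/T)$. For a large constant $B$ define
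\[
f_o(z)=\#\{q:|z-\eta_{oq}|\le Bk/T\},\qquad f^*_o(y)=\#\{p:|y-\xi_{po}|\le Bk/T\}.
\]
Up to a negligible error, \eqref{eq: Cauchy} is $\lessapprox T^8A^{-2}k^{-4}I$, where
\[
I=\mathbb E_\tau\sum_{u,v}\iint\sum_of_o(z)f_o^*(y)\,|U_{u,v}(z,y)|^2dzdy .
\]
Since $T^8A^{-2}k^{-4}\cdot T^2k^2n^2=X^2T^4$, it remains to prove
\begin{equation}\label{eq: goal I}
I\lessapprox A^{-2}T^2k^2n^2+\CE^{1/2}A^{3/2}T^2k^{3/4}n^3 .
\end{equation}

\subsection{The Low Frequencies}

Write $f_o=f_o^\flat+f_o^\sharp$ with $f_o^\flat=f_o*\phi_{Ak/T}$, and likewise for $f_o^*$. By Lemma \ref{lem: spacing}, we have $\sum_of_o\lessapprox1$. For fixed $o$, there are $\lessapprox1$ factors $q$ for which $\eta_{oq}$ lies in a given disc of radius $O(Ak/T)$. Hence $f_o^\flat\lessapprox A^{-2}$. The same bounds hold for $f_o^*$. It follows that
\[
\sum_o\big(f_o(z)f^*_o(y)-f_o^\sharp(z)f_o^{*\sharp}(y)\big)\lessapprox A^{-2}.
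\]
By \eqref{eq: orthogonality}, the integral of $|U_{u,v}|^2$ over $D_0\times D_1$ is
\[
\ll\sum_{l,m,r}\ \sum_{l',m',r'}(1+T|\xi_{ulm}-\xi_{ul'm'}|)^{-10}(1+T|\eta_{mrv}-\eta_{m'r'v}|)^{-10}\lessapprox(Tn/k)^2 .
\]
Here we sum first over $r'$ and then over $l',m'$, using Lemma \ref{lem: spacing}. There are $\lessapprox k^4$ pairs $(u,v)$. So replacing $f_o,f_o^*$ by $f_o^\sharp,f_o^{*\sharp}$ changes $I$ by at most the first term of \eqref{eq: goal I}.

Next, $\sum_of_o^\sharp(z)f_o^{*\sharp}(y)$ is the mean of $f(z)f^*(y)$ over all choices of signs $\epsilon_o=\pm1$, where
\[
f=\sum_o\epsilon_of_o^\sharp,\qquad f^*=\sum_o\epsilon_of_o^{*\sharp}.
\]
Both functions are $\lessapprox1$. Fix the signs. Let $L$ and $L^*$ be the transforms of $f$ and $f^*$ as in Lemma \ref{lem: L4}. On opening the square, we are left with
\begin{equation}\label{eq: I sharp}
I^\sharp=\sum_{u,v}\sum_{l,m,r}\sum_{l',m',r'}\alpha\,\overline{\alpha'}\;\mathbb E_\tau\,\chi\Big(\frac{c_{ulmrv}}{c_{ul'm'r'v}}\Big)L(\xi_{ulm},\xi_{ul'm'})L^*(\eta_{mrv},\eta_{m'r'v}),
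\end{equation}
where $\alpha=\alpha_1(l)\alpha_2(m)\alpha_3(r)$ and $\alpha'=\alpha_1(l')\alpha_2(m')\alpha_3(r')$.

\subsection{Splitting into Blocks}

Let $\rho=T^{-\varepsilon}/A$, which is much larger than $1/n$ and $1/k$. By \eqref{eq: product},
\begin{equation}\label{eq: difference}
k\,|\xi_{ulm}-\xi_{ul'm'}|\asymp|\xi_{lm}-\xi_{l'm'}|=|\xi_l-\xi_{l'}|+O(1/n).
\end{equation}
If $|\xi_l-\xi_{l'}|<\rho$, then the $j$-th derivatives in $z$ of the kernel defining $L(\xi_{ulm},\xi_{ul'm'})$ are $O((\rho T/k)^j)$. Convolution with $\phi_{Ak/T}$ changes this kernel negligibly, so its integral against $f_o^\sharp$ is negligible. The same reasoning applies to $L^*$. We may thus assume that
\[
|\xi_l-\xi_{l'}|\ge\rho,\qquad|\eta_r-\eta_{r'}|\ge\rho .
\]
Triples $(u,l,l')$ and $(v,r,r')$ that satisfy these conditions will be called \emph{rows} and \emph{columns}.

Now perform the $\tau$-integration inside the integrals defining $L$ and $L^*$. Their kernels have the form $\chi(1+O(1/k))$, and $f,f^*$ do not depend on $\tau$. Hence a term of \eqref{eq: I sharp} is negligible unless
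\begin{equation}\label{eq: equal lengths}
\log|c_{ulmrv}/c_{ul'm'r'v}|\ll1/k .
\end{equation}
By \eqref{eq: product},
\begin{equation}\label{eq: triple}
c_{ulmrv}=c_m\cdot c_{ul}(\xi_m-\eta_{ul})\cdot c_{rv}(\xi_{rv}-\eta_m)\cdot\Big(1-\frac{c_m^{-2}}{(\xi_m-\eta_{ul})(\xi_{rv}-\eta_m)}\Big).
\end{equation}
Let $Q$ and $Q'$ be the cubes containing $m$ and $m'$. Attach to each row and each column the numbers
\[
\sigma=\log\bigg|\frac{c_{ul}(\xi_Q-\eta_{ul})}{c_{ul'}(\xi_{Q'}-\eta_{ul'})}\bigg|,\qquad
\sigma^*=\log\bigg|\frac{c_{rv}(\xi_{rv}-\eta_Q)}{c_{r'v}(\xi_{r'v}-\eta_{Q'})}\bigg| .
\]
Let $\CR_j$ be the set of rows with $\lfloor k\sigma\rfloor=j$, and $\CC_{j^*}$ the set of columns with $\lfloor k\sigma^*\rfloor=j^*$. The indices are $O(k)$, and these sets do not depend on $t_Q,t_{Q'}$. Condition \eqref{eq: equal lengths} implies
\begin{equation}\label{eq: admissible}
j+j^*+k\log|t_Q/t_{Q'}|\ll1 .
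\end{equation}
We keep exactly those blocks $\CR_j\times\CC_{j^*}$ that satisfy \eqref{eq: admissible} with a large constant. All sums over $j,j^*$ below are restricted in this way. This is our only use of the average over $\tau$, and from now on $\tau$ is fixed.

For given $m,m'$, only the last factor in \eqref{eq: triple} links a row to a column. Put
\[
a=\frac1{\xi_Q-\eta_{ul}},\quad a'=\frac1{\xi_{Q'}-\eta_{ul'}},\quad
b=\frac1{\xi_{rv}-\eta_Q},\quad b'=\frac1{\xi_{r'v}-\eta_{Q'}} .
\]
For $\beta,\beta'\in\BC$, let $\mathbf K(\beta,\beta')$ be the matrix on $\CR_j\times\CC_{j^*}$ with entries
\[
\exp\big(iH\,\Re(\beta ab-\beta'a'b')\big).
\]
Set $\beta_Q=-2\tau/(Tt_Q^2)$, so that $|\beta_Q|\asymp1$. Suppose that
\begin{equation}\label{eq: beta}
|\beta-\beta_Q|\le1/H,\qquad|\beta'-\beta_{Q'}|\le1/H .
\end{equation}
Since $\tau/M^2\ll1$, the linking factor in \eqref{eq: I sharp} is the entry of $\mathbf K(\beta,\beta')$ times a smooth weight in $(\eta_{ul},\eta_{ul'},\xi_{rv},\xi_{r'v})$. By separation of variables, that weight increases the operator norm by at most a constant factor.

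The operator norm of $\mathbf K$ is at most $\|\mathbf K\|_4=(\mathrm{tr}(\mathbf K\mathbf K^*)^2)^{1/4}$. Let $\CN=\CN(Q,Q',j,j^*)$ be the infimum of $\|\mathbf K(\beta,\beta')\|_4$ over \eqref{eq: beta}. Then $I^\sharp$ is majorized by the supremum over $\tau$ of
\begin{equation}\label{eq: blocks}
\sum_{m,m'}\sum_{j,j^*}\CN\cdot\Big(\sum_{\CR_j}|L|^2\Big)^{1/2}\Big(\sum_{\CC_{j^*}}|L^*|^2\Big)^{1/2}.
\end{equation}

\subsection{The Norms of the Blocks}

Put $R=kn^4$ and $F(s)=(1+ns)^{3/2}(ns)^{1/2}$.

\begin{lem}\label{lem: rows}
We have $\#\CR_j\lessapprox R$. For $1/H\le s,s'\ll1$, the number of pairs of rows in $\CR_j$ with $|a_1-a_2|\le s$ and $|a_1'-a_2'|\le s'$ is $\lessapprox RAkF(s)F(s')$. The same bounds hold for the columns.
\end{lem}

\begin{proof}
By \eqref{eq: product}, we have $c_{ul}(\xi-\eta_{ul})=c_uc_l(\xi-\eta_l)(l(\xi)-\eta_u)$. Thus, for fixed $l,l'$,
\[
\sigma=\log\bigg|\frac{l(\xi_Q)-\eta_u}{l'(\xi_{Q'})-\eta_u}\bigg|+\text{constant}.
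\]
As a function of $\eta_u$, this has gradient of size $\asymp|\xi_l-\xi_{l'}|$, and its level sets are circles or lines. So for a row of $\CR_j$ the point $\eta_u$ lies within $O(1/(k|\xi_l-\xi_{l'}|))$ of a fixed circle or line. If $\eta_u$ is also confined to a disc of radius $\theta\ge1/k$, then Lemma \ref{lem: spacing} leaves
\begin{equation}\label{eq: band}
\lessapprox k\theta/|\xi_l-\xi_{l'}|
\end{equation}
choices for $u$. Take $\theta=1$ and sum over $l,l'$, using Lemma \ref{lem: spacing} again. This proves the first claim.

Now fix the first row, and let $(u,l,l')$ be the second. Then $\eta_{ul}$ and $\eta_{ul'}$ are known to within $O(s)$ and $O(s')$. As $\eta_{ul}=\eta_l+O(1/n)$, there are $\lessapprox(1+ns)^2(1+ns')^2$ choices for $l,l'$. The map $\eta_u\mapsto\eta_{ul}$ contracts distances by a factor $\asymp n$. Hence \eqref{eq: band} applies with $\theta\asymp\min(1,ns,ns')$. Finally, use $|\xi_l-\xi_{l'}|\ge\rho$ and
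\[
\min(1,ns,ns')\le\min(1,ns)^{1/2}\min(1,ns')^{1/2}.
\]
For the columns, interchange the roles of $\xi$ and $\eta$.
\end{proof}

\begin{lem}\label{lem: norms}
We have $\sum_{Q,Q'}\sum_{j,j^*}\CN^4\lessapprox H^{12}kA^2R^3$.
\end{lem}

\begin{proof}
Fix $\xi_Q,\eta_Q,\xi_{Q'},\eta_{Q'},j,j^*$. Let $\beta$ and $\beta'$ be independent random variables. Suppose that each has a smooth radial density adapted to an annulus about $0$ of radius $\asymp1$ and width $\asymp1/k$. The Fourier transform of such a density at $\zeta$ is $O(\omega(|\zeta|))$, where
\[
\omega(x)=(1+x)^{-1/2}(1+x/k)^{-10}.
\]
Expanding the trace gives
\[
\mathbb E\,\|\mathbf K\|_4^4\ll\sum\omega\big(H|a_1-a_2||b_1-b_2|\big)\,\omega\big(H|a'_1-a'_2||b'_1-b'_2|\big),
\]
where the sum is over two rows and two columns. Divide the four differences into dyadic ranges, the lowest range being $[0,1/H]$. By Lemma \ref{lem: rows},
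\[
\mathbb E\,\|\mathbf K\|_4^4\lessapprox(RAk)^2\Big(\max_{1/H\le s,t\ll1}F(s)F(t)\,\omega(Hst)\Big)^2 .
\]
Since $(1+ns)(1+nt)\ll n(1+nst)$ and $H/k=n$, the maximum is
\[
\ll n^{3/2}\cdot n(st)^{1/2}\cdot(Hst)^{-1/2}=n^2k^{-1/2}.
\]
Consequently $\mathbb E\,\|\mathbf K\|_4^4\lessapprox A^2R^3$.

Now let $t_Q,t_{Q'}$ vary subject to \eqref{eq: admissible}. The sets \eqref{eq: beta} have volume $\asymp H^{-4}$ and bounded overlap. On their union, $\log|\beta/\beta'|$ is constant up to $O(1/k)$. The union is therefore covered by $O(k)$ products of two annuli as above, each of volume $O(k^{-2})$. Hence
\[
\sum_{t_Q,t_{Q'}}\CN^4\lessapprox H^4k^{-1}A^2R^3 .
\]
There are $O(H^8k^2)$ choices for the parameters fixed at the start.
\end{proof}

\subsection{The High Frequencies}

For given $Q,Q'$ there are $O(k)$ pairs $(j,j^*)$. By Cauchy's inequality and Lemma \ref{lem: norms},
\begin{equation}\label{eq: N2}
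\sum_{m,m'}\sum_{j,j^*}\CN^2\ll k^{1/2}\Big(\sum_Q\mu(Q)^2\Big)\Big(\sum_{Q,Q'}\sum_{j,j^*}\CN^4\Big)^{1/2}\lessapprox\CE M^4kAR^{3/2}.
\end{equation}

Next, a cube of side $1/T$ contains $(\xi_{ulm},\xi_{ul'm'})$ for $\lessapprox1$ tuples $(u,l,m,l',m')$. For a row, \eqref{eq: difference} shows that $|\xi_{ulm}-\xi_{ul'm'}|\gg\rho/k$. Apply \eqref{eq: locally constant} with $\Delta=T^{-1-\varepsilon}$, and then Lemma \ref{lem: L4} with dyadic $h\gg\rho/k$. This gives
\begin{equation}\label{eq: L4 sum}
\sum_{m,m'}\sum_{\text{rows}}|L|^4\lessapprox(Ak)^2 ,
\end{equation}
and similarly for $L^*$. By Lemma \ref{lem: rows}, it follows that
\[
\sum_{m,m'}\sum_j\Big(\sum_{\CR_j}|L|^2\Big)^2\lessapprox R(Ak)^2 .
\]
In \eqref{eq: admissible}, each of $j,j^*$ determines the other up to $O(1)$. So H\"older's inequality with exponents $2,4,4$ bounds \eqref{eq: blocks} by
\[
\lessapprox\big(\CE M^4kAR^{3/2}\big)^{1/2}R^{1/2}Ak=\CE^{1/2}A^{3/2}T^2k^{3/4}n^3 .
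\]
This establishes \eqref{eq: goal I}, and with it Proposition \ref{prop: main}.

\section{The Prime Geodesic Theorem}

\subsection{ }

Write $X=Z^{335}$. For $T=Z^{112-\vartheta}$ with $0\le\vartheta\le1/2$, choose
\[
A=Z^{1-2\vartheta},\qquad k=Z^{14-5\vartheta/8},\qquad n=Z^{14+3\vartheta/8}.
\]
The conditions \eqref{eq: parameters} hold as soon as $A\ge A_0$. Moreover,
\[
A^{7/2}nk^{-5/4}=Z^{-187\vartheta/32}\le1 .
\]
Thus Proposition \ref{prop: main} becomes
\begin{equation}\label{eq: final}
\frac1T\int_T^{2T}|S(\tau)|d\tau\ll XT^{2+\varepsilon}\big(K^C/A+K^{-1/2}\big).
\end{equation}
In this range $S_0(\tau)\ll1$, and negative $\tau$ are covered by complex conjugation. We now apply Lemma \ref{lem: smoothing} and divide its integral into dyadic ranges $|\tau|\asymp T$.

\subsection{ }

Suppose first that $\Gamma$ is cocompact, and take $U=Z^{112}$. Then $X^2/U=Z^{558}$. The ranges with $T^2\le A_0Z^{223}$ contribute $O(Z^{558})$, by \eqref{eq: trivial}. In the other ranges $A\ge A_0$, and the cocompact form of \eqref{eq: final} gives
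\[
XT^{2+\varepsilon}/A\ll Z^{558+\varepsilon}.
\]
The error is therefore $O(X^{558/335+\varepsilon})$, and $558/335=5/3-1/1005$.

\subsection{ }

For general $\Gamma$, take $K=Z^{1/(5C+3)}$. Define $\delta$ by $K^{1/2}=X^{4\delta}$, and take $U=X^{1/3+\delta}$, which is less than $Z^{112}$. Then $X^2/U=X^{5/3-\delta}$. By \eqref{eq: trivial}, the ranges with $T\le Z^{112-2/5}$ contribute
\[
\ll X^{5/3}Z^{-2/15}\ll X^{5/3-\delta}.
\]
In the other ranges $A\ge Z^{1/5}\ge K^{C+1/2}$. By \eqref{eq: final}, they contribute
\[
\ll XU^{2+\varepsilon}K^{-1/2}\ll X^{5/3-2\delta+\varepsilon}.
\]
In both cases, Theorem \ref{thm: main} follows on replacing $X$ by $X/2^j$ and summing over $j$.

\end{document}
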